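\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{Fujita's spectrum conjectures in arbitrary characteristic}
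\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Fujita's spectrum and log spectrum conjectures are shown to hold in every dimension and every characteristic, uniformly in the characteristic. A fibration theorem takes the place of the minimal model program.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fujita proposed to classify polarized varieties by the amount of the polarization that must be added to the canonical class to make it pseudo-effective, see \cite{Fuj92} and \cite{Fuj96}. We use his invariant in the following form.

\begin{definition}
A polarized pair $(X,\Delta;L)$ consists of a smooth projective variety $X$ over an algebraically closed field, an $\rr$-divisor $\Delta$ with simple normal crossing (snc) support and coefficients in $[0,1]$, and an ample Cartier divisor $L$. Its pseudo-effective threshold is
\[
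\tau(X,\Delta;L):=\inf\{t\ge 0 \mid K_X+\Delta+tL \text{ is pseudo-effective}\}.
\]
The number $-\tau(X,\Delta;L)$ is its Kodaira energy.
\end{definition}

Fujita made two conjectures about these numbers in a fixed dimension. The \emph{spectrum conjecture} predicts that for $\Delta=0$ they accumulate only at zero. The \emph{log spectrum conjecture} predicts that for reduced $\Delta$ they satisfy the ascending chain condition. Over the complex numbers both are theorems of Di Cerbo \cite{DiC12}, \cite{DiC16}, and Han and Li \cite{HL20} extended them to nef and big polarizations. These proofs use the minimal model program of \cite{BCHM} to reach a Mori fiber space, and then the boundedness theorems of \cite{HMX14} or \cite{Bir19} and their generalizations.

In characteristic $p$ the threshold is the exponent in Manin's conjecture over global function fields, see \cite{LT26}. There, neither those boundedness theorems nor resolution of singularities are available in arbitrary dimension. We show that both conjectures hold nevertheless, even if the characteristic is allowed to vary.

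\begin{theorem}\label{spectrum}
Fix $n$ and consider the polarized pairs of dimension $n$ over all algebraically closed fields.
\begin{enumerate}
\item For every $\epsilon>0$, the thresholds $\tau(X,0;L)$ take only finitely many values in $[\epsilon,\infty)$.
\item The thresholds $\tau(X,\Delta;L)$ with $\Delta$ reduced satisfy the ACC.
\end{enumerate}
\end{theorem}

The proof allows more general coefficients, and it also compares different characteristics.

\begin{definition}
Let $I\subseteq[0,1]$ and let $p$ be a prime or zero. We write $\T^p_n(I)$ for the set of thresholds of $n$-dimensional polarized pairs in characteristic $p$ whose nonzero coefficients lie in $I$. We put $\T_n(I):=\bigcup_{p\geq 0}\T_n^p(I)$.
\end{definition}

Theorem \ref{spectrum} is contained in the cases $I=\emptyset$ and $I=\{1\}$ of the main theorem.

\begin{theorem}\label{main}
Fix a positive integer $n$, a set $I\subseteq[0,1]$ and $\epsilon>0$.
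\begin{enumerate}
\item If $I$ satisfies the DCC, then $\T_n(I)$ satisfies the ACC.
\item If $I$ is finite and $1\notin I$, then $\T_n(I)\cap[\epsilon,\infty)$ is finite.
\item If $I$ is finite and $1\notin I$, then for all sufficiently large primes $p$
\[
\T^p_n(I)\cap[\epsilon,\infty)=\T^0_n(I)\cap[\epsilon,\infty).
\]
\end{enumerate}
\end{theorem}

Behind this is a structure theorem. We construct an almost holomorphic fibration of $X$ itself whose generic fiber $G$ has bounded degree, and such that a fixed adjoint divisor has very large Seshadri constant along $G$ (Theorem \ref{fibration}). The fiber is regular but need not be smooth. Frobenius traces allow us to extend adjoint sections from it all the same (Theorem \ref{extension}). It follows that the threshold of $X$ equals that of $G$ in case (2), and is close to it in case (1). The minimal model program is used only in characteristic zero, in Lemma \ref{spread}, to control large primes. For a fixed prime it is not needed.

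As in \cite{DiC12}, the ACC implies effective birationality of adjoint linear systems, see Section 6. Our constants are not effective, and we do not prove that the thresholds are rational in small characteristic.

The methods have several sources. The zero estimate in Section 3, and its use to bound Seshadri constants, adapt ideas of Demailly \cite{Dem93} and of Ein, Lazarsfeld and Nakamaye \cite{ELN96}. Degrees are bounded through chains of curves as in \cite{KMM92}. Section 4 follows the induction of Siu \cite{Siu98} and P\u{a}un \cite{Pau07}, treats the boundary as in \cite{HM06} and \cite{HMX13}, and replaces vanishing theorems by traces as in Schwede's work \cite{Sch14}.

\section{Preliminaries}

A set of real numbers satisfies the ACC (resp.\ the DCC) if it contains no strictly increasing (resp.\ strictly decreasing) infinite sequence. A stratum of an snc divisor is an irreducible component of an intersection of some of its components. We often omit pull-backs and restrictions of divisors from the notation.

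\begin{definition}
Let $X$ be a smooth projective variety over an algebraically closed field $k$. A fibration of $X$ is a proper surjective morphism $f\colon X^0\to Z$ from a dense open subset of $X$ to a variety, such that $F:=k(Z)$ is algebraically closed in $k(X)$.
\end{definition}

The generic fiber $G$ is a closed subscheme of $X_F$, and it is geometrically irreducible with $H^0(G,\oo_G)=F$. Its local rings are local rings of $X$. Hence $G$ is regular and integral, an snc divisor on $X$ restricts to an snc divisor on $G$, and each stratum restricts to an irreducible or empty set. Moreover $K_G=K_X|_G$. We define $\tau(G,\Delta;L)$ using the restricted divisors, with value $0$ if $\dim G=0$. Effective divisors restrict to effective divisors, so
\[
\tau(G,\Delta;L)\le\tau(X,\Delta;L).
\]

Since $L$ is ample, thresholds are continuous and non-increasing in the coefficients of $\Delta$. For rational coefficients they are detected by sections of multiples of $K+\Delta+tL$ with $t\in\qq$. So they are unchanged by field extensions which keep the variety regular and integral, and they do not increase under specialization.

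\begin{lemma}\label{mori}
If $(X,S;L)$ is a polarized pair of dimension $n$ with $S$ reduced, then $K_X+S+(n+1)L$ is nef.
\end{lemma}

\begin{proof}
For $S=0$ this follows from Mori's cone theorem \cite{Mor82}, which holds in every characteristic. That case also deals with curves not contained in $S$. For a curve in a component of $S$, use adjunction and induction on $n$.
\end{proof}

In particular all thresholds are at most $n+1$. Taking a convex combination with $K_X+(n+1)L$, we get for $0\le\eta\le1$
\begin{equation}\label{convex}
\tau(G,\Delta;L)\le\tau(G,(1-\eta)\Delta;L)\le\tau(G,\Delta;L)+(n+1)\eta .
\end{equation}

The next statement is \cite[Corollary 3.2]{MS14}.

\begin{theorem}[Musta\c{t}\u{a} and Schwede]\label{MS}
Let $H$ be an ample Cartier divisor on a smooth projective $n$-fold $X$ in characteristic $p>0$. If the Seshadri constant of $H$ exceeds $2n$ at every point, then $K_X+H$ is very ample.
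\end{theorem}

We also need the quotient by curves of bounded degree.

\begin{theorem}[Campana; Koll\'ar, Miyaoka and Mori]\label{quotient}
Let $X\subseteq\pp^N$ be a smooth projective $n$-fold and let $e\ge1$. There is a fibration of $X$ with the following properties, over every algebraically closed extension of the ground field.
\begin{enumerate}
\item Any two points of a fiber are joined by a chain of at most $2^ne$ integral curves of degree at most $e$.
\item A subvariety of degree at most $e$ which meets a fiber is contained in it.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the closure, in the Hilbert scheme, of the family of integral curves of degree at most $e$. It is a proper family of connected curves, each with at most $e$ components. By \cite[Theorem IV.4.16]{Kol96}, valid in every characteristic, there is a proper morphism $X^0\to Z$ whose fibers are full equivalence classes for chains of these curves, and chains of length less than $2^n$ suffice. Take its Stein factorization. This gives (1), and (2) for curves. Both assertions concern families of finite type, so they persist after field extension. Finally, two points of a subvariety of degree at most $e$ lie on a one-dimensional linear section, which is connected and has degree at most $e$.
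\end{proof}

We use two theorems of Fujita in their characteristic free forms.
\begin{itemize}
\item \emph{Approximation} \cite{Tak07}. The volume of a big divisor $D$ on a projective $n$-fold is $\sup_l M_l^n/l^n$, where $M_l$ is the moving part of $|lD|$ on the blow-up of its base ideal.
\item \emph{Vanishing} \cite[Theorem 1.5]{Kee03}. On a projective scheme over a Noetherian ring, let $\mathcal F$ be coherent and $H$ ample. There is $l_0$ such that $H^i(\mathcal F(lH+P))=0$ for $i>0$, $l\ge l_0$ and every nef Cartier divisor $P$.
\end{itemize}

The last lemma links characteristic zero to large primes.

\begin{lemma}\label{spread}
Let $T$ be an integral scheme of finite type over $\zz$ whose generic point $\zeta$ has characteristic zero. Consider a smooth projective family over $T$ with geometrically connected fibers, a relative snc boundary $\Delta$ and a relatively ample $\qq$-divisor $L$. Then the threshold $\tau_h$ of the geometric fiber over $h$ is constant on a dense open subset of $T$.
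\end{lemma}

\begin{proof}
We have $\tau_h\le\tau_\zeta$, so assume $\tau_\zeta>0$. On the geometric generic fiber $X$, the divisor $D=K_X+\Delta+\tau_\zeta L$ is pseudo-effective and not big. It is $\rr$-linearly equivalent to $K_X+\Delta'$ with $(X,\Delta')$ klt and $\Delta'$ big. By \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM} there is a birational contraction $X\dashrightarrow X'$ on which $D$ becomes semiample. The resulting morphism has positive dimensional fibers. General complete intersection curves in general fibers avoid any given subset of codimension two in $X'$. They therefore give a covering family of curves $C$ on $X$ with $D\cdot C=0$. This family spreads out to the geometric fibers over a dense open subset of $T$, and there it forces $\tau_h\ge\tau_\zeta$.
\end{proof}

\section{Fibrations with bounded fibers}

In this section $k$ is algebraically closed of characteristic $p>0$ and $X$ is a smooth projective variety of dimension $n\geq 1$ over $k$. A very ample divisor $A$ is called \emph{admissible} if $A-K_X$ is nef. We fix such an $A$, measure degrees with it, and put $\nu:=6n+8$.

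Let $k'$ be a finitely generated extension of $k$, possibly $k$ itself, and let $X':=X_{k'}$. This is a localization of a smooth $k$-variety. For an ideal sheaf $\fb$ on $X'$, let $\fb^{(j)}\supseteq\fb$ be the ideal generated by the images of $\fb$ under the $k$-linear differential operators of order at most $j$. In \'etale coordinates these operators are spanned by the Hasse derivatives $\partial^{(\alpha)}$ with $|\alpha|\le j$. Note that the elements of $k'$ are differentiated too. Since $k$ is perfect, a regular system of parameters at any scheme point $\xi$ extends to \'etale coordinates, and so
\begin{equation}\label{order}
\ord_\xi\fb^{(j)}=\max\{\ord_\xi\fb-j,\,0\}.
\end{equation}

\begin{lemma}\label{derive}
If $\fb\otimes\oo(lA)$ is globally generated, then so is $\fb^{(j)}\otimes\oo((l+\nu j)A)$.
\end{lemma}

\begin{proof}
Fix a closed point $y\in X$. We prove generation over a neighborhood of $y$. Choose $s_0,\dots,s_n\in H^0(X,A)$ with $s_0(y)\neq0$ which define a finite morphism $X\to\pp^n$, \'etale at $y$. Let $J\in H^0(X,K_X+(n+1)A)$ be its Jacobian.

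Let $t$ be the coordinates of any standard chart of $\pp^n$. We claim that $J^{2|\alpha|}\partial_t^{(\alpha)}$ preserves $\oo_X$ over this chart. Take local \'etale coordinates $w$ on $X$ and put $M=\partial t/\partial w$, so that locally $J=\det M$. Write the Taylor expansion as $t(w+h)=t+Mh+Q(h)$, where $Q$ has order at least two. For indeterminates $u=(u_1,\dots,u_n)$, the equation
\[
v=\operatorname{adj}(M)\bigl(u-J^{-2}Q(Jv)\bigr)
\]
has regular coefficients. By iteration it has a solution $v$ with entries in $(u)\oo_X[[u]]$. Then $t(w+Jv)=t+J^2u$. Hence, for a regular function $\varphi$,
\[
\sum_\alpha J^{2|\alpha|}\partial_t^{(\alpha)}(\varphi)\,u^\alpha=\varphi(w+Jv)\in\oo_X[[u]],
\]
which proves the claim.

The divisor $(2n+3)A-K_X=K_X+(2n+1)A+2(A-K_X)$ is very ample by Theorem \ref{MS}. Multiplying $J$ by one of its sections, we get $J_1\in H^0(X,(3n+4)A)$ with $J_1(y)\ne0$. The expression $s_0^{|\alpha|}\partial^{(\alpha)}_{s_1,\dots,s_n}$ is a global differential operator on $\oo_{\pp^n}(l)$. It extends uniquely to an operator $P_\alpha$ on rational sections of $\oo_X(lA)$. By the claim, for $|\alpha|\le j$,
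\[
J_1^{2j}P_\alpha\colon\oo_X(lA)\to\oo_X((l+\nu j)A)
\]
is a global differential operator of order at most $|\alpha|$.

The Hasse derivatives $\partial^{(\beta)}$ attached to a separating transcendence basis of $k'/k$ also act globally on $\oo_{X'}(lA)$. Over a neighborhood of $y$, the operators $J_1^{2j}P_\alpha\partial^{(\beta)}$ with $|\alpha|+|\beta|\le j$ form a basis of the operators of order at most $j$. Apply them to global generators of $\fb\otimes\oo(lA)$ and use the Leibniz rule.
\end{proof}

\begin{definition}
Let $x\in X(k')$ and let $t$ be a positive integer. We denote by $B_t(x)\subseteq X'$ the common zero set of all $\sigma\in H^0(X',lA)$, $l\ge1$, with $\ord_x\sigma\ge tl$.
\end{definition}

The formation of $B_t(x)$ commutes with field extension.

\begin{lemma}\label{propagate}
Let $b$ be a positive integer and $\sigma\in H^0(X',lA)$. If $\ord_x\sigma\ge((1+\nu b)t+b)\,l$, then $\ord_\xi\sigma>bl$ for every $\xi\in B_t(x)$.
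\end{lemma}

\begin{proof}
By Lemma \ref{derive}, the ideal $(\sigma)^{(bl)}$ is generated by sections of $(1+\nu b)lA$. By \eqref{order} they have order at least $t(1+\nu b)l$ at $x$, so they vanish at $\xi$. Apply \eqref{order} at $\xi$.
\end{proof}

The point of the next estimate is that it does not involve $A^n$.

\begin{proposition}\label{zero}
There is an integer $C(n,t)$ such that every irreducible closed subset $W\subseteq B_t(x)$ lies in an integral closed subscheme $V\subseteq X'$ whose degree over $k'$ is at most $C(n,t)$.
\end{proposition}

\begin{proof}
Put $r=1+\nu n$, $s=rt+n$ and $C(n,t)=r^n(s^n+1)$. If $A^n\le s^n+1$, take $V=X'$. Otherwise let $E_x$ be the exceptional divisor of the blow-up of $x$. Counting conditions shows that $A-sE_x$ has volume at least $A^n-s^n>1$. Apply Fujita approximation over the algebraic closure of $k'$. We obtain $l$ such that the sections of $lA$ of order at least $sl$ at $x$ have base ideal $\fb\neq0$ and moving part $M$ with
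\[
M^n\ge l^n(A^n-s^n-1).
\]

For $0\le j\le n$ let $Z_j\subsetneq X'$ be the zero set of $\fb^{(jl)}$. By Lemma \ref{propagate}, $W\subseteq Z_n$. Choose irreducible components $V_j$ of $Z_j$ with $W\subseteq V_n\subseteq\dots\subseteq V_0$. Their dimensions are less than $n$, so $V_j=V_{j+1}=:V$ for some $j$. Put $\fa=\fb^{(jl)}$. Then $V$ is a component of the zero set of $\fa$, we have $\ord_V\fa>l$, and $\fa\otimes\oo(rlA)$ is globally generated.

Let $E_\fa\le E_\fb$ be the divisors defined by $\fa$ and $\fb$ on a common blow-up. The divisors $M=lA-E_\fb$ and $M'=rlA-E_\fa$ are base point free and $M'-rM$ is effective. Hence $M'^n\ge r^nM^n$, and
\[
r^nl^n(s^n+1)\ \ge\ (rlA)^n-M'^n\ =\ \sum_{i=0}^{n-1}E_\fa\cdot M'^{\,i}\cdot(rlA)^{n-1-i}.
\]
All terms of the sum are non-negative. Let $c$ be the codimension of $V$. The push-forward of $E_\fa\cdot M'^{\,c-1}$ is represented by an effective cycle in which the coefficient of $V$ is the Samuel multiplicity of $\fa\oo_{X',V}$, see \cite[\S4.3]{Ful98}. This multiplicity is at least $l^c$. So the term with $i=c-1$ is at least $l^n\deg V$.
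\end{proof}

We first use the estimate to find admissible divisors of a uniform shape.

\begin{proposition}\label{veryample}
There is an integer $m=m(n)\ge n+2$ such that, for every polarized pair $(X,S;L)$ of dimension $n$ in positive characteristic with $S$ reduced,
\begin{equation}\label{A}
A=(m+1)K_X+mS+m(n+2)L
\end{equation}
is admissible, and $A-S'$ is ample for every reduced divisor $0\le S'\le S$.
\end{proposition}

\begin{proof}
Put $H=K_X+S+(n+2)L$ and $A_m=K_X+mH$. By Lemma \ref{mori}, $H-S'$ is ample and
\begin{equation}\label{Alower}
A_m-(m-n-1)H=\bigl(K_X+(n+1)L\bigr)+(n+1)(H-L)\quad\text{is nef.}
\end{equation}
Let $\varepsilon$ be the infimum of $(H\cdot C)/\operatorname{mult}_xC$ over all curves $C$ and points $x\in C$. It is positive by Seshadri's criterion. By Theorem \ref{MS} and \eqref{Alower}, it suffices to show that $\varepsilon\ge\varepsilon_n$ for a constant $\varepsilon_n\in(0,1]$ depending only on $n$. We take $\varepsilon_1=1$ and use induction.

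We may assume $\varepsilon<\varepsilon_{n-1}/2$. Choose $x\in C$ with $H\cdot C<2\varepsilon\operatorname{mult}_xC$. By adjunction and induction, $C\not\subseteq S$. Let $m=\lfloor2n/\varepsilon\rfloor+1$. Then $m>n+1$, the divisor $A_m$ is admissible by Theorem \ref{MS}, and
\[
A_m\cdot C\le(m+1)H\cdot C<(4n+2)\operatorname{mult}_xC .
\]
Thus $C\subseteq B_{4n+2}(x)$ with respect to $A_m$. By Proposition \ref{zero}, $C$ lies in a subvariety $V$ of degree at most $C(n,4n+2)$. By \eqref{Alower}, $\deg V\ge(m-n-1)^{\dim V}\geq m-n-1$. This bounds $m$ in terms of $n$, and $\varepsilon>2n/m$.
\end{proof}

The following theorem is our substitute for a Mori fiber space.

\begin{theorem}\label{fibration}
Fix $n$ and a function $a\colon\zz_{>0}\to\zz_{>0}$. There is an integer $g_0$, independent of $p$, with the following property. If $A$ is admissible on $X$, then $X$ has a fibration whose generic fiber $G$ has degree $g\le g_0$ over $F$, and such that $A-a(g)E$ is nef on the blow-up of $X_F$ along $G$, where $E$ is the exceptional divisor.
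\end{theorem}

The last condition is empty if $G=X$.

\begin{proof}
Let $k'=k(X)$, let $\Omega$ be its algebraic closure and let $x\in X(k')$ be the tautological point. For $e\ge1$ let $V_e\subseteq X_\Omega$ be the reduced fiber through $x$ of the fibration of Theorem \ref{quotient}. The $V_e$ are irreducible and increase with $e$.

Apply Lemma \ref{propagate} over the ground field $\Omega$, with $b=e$. It shows that a curve of degree at most $e$ which meets $B_t(x)$ lies in $B_{(1+\nu e)t+e}(x)$. Starting from $x\in B_1(x)$ and following chains, we find $t_e$, depending only on $n$ and $e$, with $V_e\subseteq B_{t_e}(x)$. Put
\begin{gather*}
C_e=C(n,t_e),\qquad g_e=C_e^{2n+1},\qquad b_e=g_e\max_{g\le g_e}a(g),\\
t'_e=(1+\nu b_e)t_e+b_e,\qquad e^+=\max\{e,\,C_e,\,C(n,t'_e)\}.
\end{gather*}
By dimension, one of the first $n+1$ terms $e$ of the sequence $1,1^+,1^{++},\dots$ satisfies $V_e=V_{e^+}$. Fix this $e$ and its fibration. Then
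\begin{equation}\label{maximal}
\text{a subvariety of $X_\Omega$ of degree at most $e^+$ meeting $V_e$ lies in $V_e$.}
\end{equation}

\emph{Step 1: $g\le g_e$.} Let $V=(G_{k'})_{\mathrm{red}}\subseteq X_{k'}$, so that $V_\Omega$ has support $V_e$. By Proposition \ref{zero}, $V$ lies in an integral subscheme of degree at most $C_e$ over $k'$. By \eqref{maximal} this subscheme has the same dimension $d$ as $V$. Hence $\deg_{k'}V\le C_e$.

Embed $X$ in $\pp_k^{2n+1}$ by a subsystem of $|A|$. Choose coordinates $y_0,\dots,y_{2n+1}$ such that $y_0,\dots,y_d$ have no common zero on $G$. For $j>d$, the image of $G$ under $(y_0:\dots:y_d:y_j)$ is a hypersurface. Its irreducible equation $P_j$ over $F$ can be taken monic in $y_j$. The coefficients of a monic factor of $P_j$ are algebraic over $F$, and $F$ is algebraically closed in $k'$. So $P_j$ stays irreducible over $k'$. It is therefore the equation of the image of $V$, and $\deg P_j\le C_e$. The $y_j/y_0$ with $j>d$ generate the function field of $G$ over that of $\pp^d_F$, so $g\le C_e^{2n+1-d}\le g_e$.

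\emph{Step 2: nefness.} We may check this over $\Omega$. The scheme $G_\Omega$ is a fiber of $f_\Omega$. It is an irreducible local complete intersection with trivial normal bundle, and its generic local ring has length at most $g$. Let $\I$ be its ideal and put $a=a(g)$.

Let $\sigma\in H^0(X_\Omega,lA)$ satisfy $\ord_x\sigma\ge t'_el$. By Lemma \ref{propagate}, its order along $V_e$ is at least $gal$. So $\sigma$ lies in $\I^{al}$ at the generic point of $V_e$. Since $\oo/\I^{al}$ is Cohen--Macaulay, $\sigma$ lies in $\I^{al}$ everywhere. Thus $\sigma$ gives a section of $l(A-aE)$ on the blow-up.

Suppose that $(A-aE)\cdot C<0$ for an integral curve $C$ on the blow-up. Then $C$ meets $E$. It is not contained in $E$, because the normal bundle is trivial and so $-E|_E$ is nef. All the sections above vanish on $C$. So the image of $C$ lies in $B_{t'_e}(x)$, meets $V_e$ and is not contained in $V_e$. Proposition \ref{zero} over $\Omega$ now contradicts \eqref{maximal}.
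\end{proof}

\section{An extension theorem}

The next theorem will be used twice: for the generic fiber of a fibration, and for the closed fiber of a family. In both cases the subscheme is regular over a field that may be imperfect.

\begin{theorem}\label{extension}
Let $R$ be a complete regular local ring of characteristic $p>0$, possibly a field, whose residue field $\kappa$ is finite over $\kappa^p$. Let $Y$ be a regular integral scheme, projective and flat over $R$, with relative canonical divisor $K_Y$ and a reduced snc divisor $S$. Let $G$ be an integral closed subscheme of the closed fiber, with ideal $\I\subseteq\oo_Y$. Let $\Theta$ be a $\qq$-divisor supported on $S$ with coefficients in $[0,1)$, and let $B$ be an ample $\qq$-divisor. Assume that:
\begin{enumerate}
\item on a neighborhood of $G$, the ideal $\I$ is generated by functions $z_1,\dots,z_c$; at each point of $G$, these and the equations of the components of $S$ through the point are part of a regular system of parameters;
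\item each stratum of $S$ meets $G$ in a connected or empty set;
\item $B-(c+2)E$ is nef on the blow-up $\widetilde Y$ of $Y$ along $G$, where $E$ is the exceptional divisor;
\item $(K_Y+\Theta+B)|_G$ is big (no condition if $\dim G=0$).
\end{enumerate}
Then $D:=K_Y+\Theta+B$ is pseudo-effective on the generic fiber of $Y\to\Spec R$.
\end{theorem}

\begin{proof}
If $c=0$ then $G=Y$. Assume $c\ge1$.

\emph{Step 1: simplifying the boundary.} If two components of $\Theta$ meet, choose such a pair for which the sum $\theta_1+\theta_2$ of the coefficients is maximal. Blow up their intersection and give the exceptional divisors the coefficient $\max\{0,\theta_1+\theta_2-1\}$. This is less than $\theta_1$ and $\theta_2$, so every new intersecting pair has a smaller sum. Denominators stay bounded, so the process stops. We get $\mu\colon Y'\to Y$ and a boundary $\Theta'$ with disjoint components such that $K_{Y'}+\Theta'-\mu^*(K_Y+\Theta)$ is effective and exceptional.

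The centers are transverse to $G$. Each new stratum is a strict transform of an old one or a projective bundle over one, and the same description holds on $G$. So (1) and (2) hold for $\mu^{-1}(G)$ and $\mu^{-1}(S)$. Subtract from $\mu^*B$ a small exceptional $\qq$-divisor to make it ample. Then (4) persists, and (3) persists with $c+2$ replaced by any prescribed smaller positive number. Pseudo-effectivity descends by push-forward. So we may assume that the components of $\Theta$ are disjoint, and replace (3) by the condition that $B-aE$ is nef for some $a>c+1$. In particular $B-E$ is ample.

Choose an effective $\Gamma\sim_\qq D|_G$. By (2), each component of $\Theta$ cuts out a prime divisor on $G$ or misses $G$. So the common part of $\Theta|_G$ and $\Gamma$ is the restriction of a divisor between $0$ and $\Theta$, which we subtract from $\Theta$. This only strengthens the conclusion. Thus we may assume that $\Gamma$ contains no component of $\Theta|_G$.

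Choose $r$ large and divisible, so that $r\Theta$ is integral, $rB$ is very ample, and $r\Gamma$ is the divisor of a nonzero section $\sigma\in H^0(G,rD)$. We may also require
\begin{equation}\label{jets}
H^1(Y,\I^{j}(rB))=H^1(\widetilde Y,rB-jE)=0\qquad\text{for }1\le j\le(c+1)r+1 .
\end{equation}
Indeed, fix a large and divisible $l_0$ for Fujita vanishing with respect to $B-E$. For $j\ge l_0$ in this range and $r\gg0$, the divisor $rB-jE-l_0(B-E)$ is nef. The finitely many $j<l_0$ are covered by Serre vanishing on $Y$.

Write $r\Theta=\Delta_1+\dots+\Delta_r$, where the $\Delta_l$ are reduced, possibly zero. Put $N_l=K_Y+\Delta_l$.

\emph{Step 2: traces.} Let $q=p^e$ and let $\Fr$ be the absolute Frobenius, which is finite. Duality gives the trace $\Fr_*\omega_Y\to\omega_Y$ and its iterates. Fix $l$, put $N=N_l$, and let $x$ be the canonical section of $\oo_Y(\Delta_l)$. Multiplication by $x^{q-1}$ followed by the trace defines, for every Cartier divisor $P$,
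\[
\phi^e\colon\Fr^e_*\oo_Y(N+qP)\to\oo_Y(N+P).
\]
Put $z=z_1\cdots z_c$. Since $z^{q-1}\I\subseteq\I^{[q]}$, the formula $\phi_G^e(u|_G)=\phi^e(z^{q-1}u)|_G$ defines maps
\[
\phi_G^e\colon\Fr^e_*\oo_G(N+qP)\to\oo_G(N+P),
\]
which are the iterates of $\phi_G^1$.

Let $s$ be a section of a line bundle on $G$. By Fedder's criterion \cite{Fed83}, the map $\phi^e_G(s\,\cdot\,)$ is surjective at $y\in G$ if and only if $x^{q-1}s\notin\fm_{G,y}^{[q]}$. The divisor $\Delta_l|_G$ is regular. So $\phi_G^e$ is surjective, and so is $\phi^e_G(s\,\cdot\,)$ for $e\gg0$, provided that $s\neq0$ vanishes identically on no component of $\Delta_l|_G$.

Now let $H$ be a sufficiently large multiple of an ample divisor, and put
\[
M_0=H+rB,\qquad M_l=M_{l-1}+N_l,\qquad\text{so that}\quad M_r=H+rD .
\]
We can arrange that:
\begin{itemize}
\item[(a)] $H$ is very ample, $H^1(Y,\I^j(H))=0$ for $j=1,2$, and the multiplication $H^0(G,H)\otimes H^0(G,rB)\to H^0(G,M_0)$ is onto;
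\item[(b)] each $M_l|_G$ is very ample, and $H^0(G,M_l)^{\otimes j}\to H^0(G,jM_l)$ is onto for all $j\ge1$;
\item[(c)] $\phi^e_G\colon H^0(G,N_l+qM_{l-1})\to H^0(G,M_l)$ is onto for all $l$ and $e$.
\end{itemize}
For (c), apply Fujita vanishing to the kernel of $\phi^1_G$ twisted by $p^jM_{l-1}$ for $j\ge0$, and compose.

\emph{Step 3: the inductive step.} Let $i,J\ge0$ be integers and $M$ a Cartier divisor. We say that $\Lambda(i,M,J)$ holds if, for every $w\in H^0(G,M)$ and every monomial $z^\alpha=z_1^{\alpha_1}\cdots z_c^{\alpha_c}$ with $|\alpha|\le J$, some section in
\[
H^0\bigl(Y,\I^{|\alpha|}(irD+M)\bigr)
\]
has leading term $\sigma^iwz^\alpha$. Here the leading term is the class modulo $\I^{|\alpha|+1}$. We claim that
\begin{equation}\label{step}
\Lambda(i,M_{l-1},J+c+1)\ \Longrightarrow\ \Lambda(i,M_l,J).
\end{equation}
Write $M=M_{l-1}$, $N=N_l$ and $P=irD+M$.

Choose a nonempty finite set $\Sigma$ of closed points of $G\setminus\Supp\Gamma$ which meets every component of $\Delta_l|_G$. The rational map given by the sections of $P$ is defined and quasi-finite at the points of $\Sigma$. Indeed, the sections with $|\alpha|=1$ show that the fiber through such a point is locally contained in $G$, and those with $\alpha=0$ embed $G\setminus\Supp\Gamma$.

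Take the Stein factorization $Y^\sharp\to W$ of the induced morphism on the graph $Y^\sharp$. By Zariski's main theorem it is an isomorphism over a neighborhood of the image of $\Sigma$. Push the pull-back of $\oo_Y(N)$ forward to $W$ and twist by a large power $q_0$ of the ample bundle $\oo_W(1)$. Serre's theorem gives a section generating it at the image of $\Sigma$. As $Y$ is normal, we obtain
\[
s\in H^0(Y,N+q_0P)
\]
which vanishes at no point of $\Sigma$.

By Step 2, $\phi_G^{e_0}(s\,\cdot\,)\colon\Fr_*^{e_0}\oo_G(-q_0P)\to\oo_G(N)$ is surjective for some $e_0$. Twist it by $p^{e-e_0}M$, and use Serre vanishing and then (c). For $e\gg0$ we find that
\begin{equation}\label{onto}
H^0(G,qM-q_0P)\to H^0(G,N+M),\qquad w\mapsto\phi^e_G(sw),
\end{equation}
is onto.

Let $|\alpha|\le J$ and put $\beta=q\alpha+(q-1,\dots,q-1)$. For $e\gg0$ we have $|\beta|\le(q-q_0)(J+c+1)$. Let $w\in H^0(G,qM-q_0P)$, so that $\sigma^{iq_0}w\in H^0(G,(q-q_0)M)$. By (b) and the hypothesis, a sum of products of $q-q_0$ sections of $P$ has leading term
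\[
\sigma^{i(q-q_0)}\cdot\sigma^{iq_0}w\cdot z^\beta .
\]
Multiplying by $s$, we get $u\in H^0(Y,N+qP)$ with leading term $\sigma^{iq}swz^\beta$.

If $|\gamma|>|\beta|=q|\alpha|+c(q-1)$, then $\sum_j\lfloor\gamma_j/q\rfloor>|\alpha|$. Hence
\[
\I^{|\beta|+1}\subseteq(\I^{|\alpha|+1})^{[q]},
\]
and terms of higher order do not affect $\phi^e(u)$ modulo $\I^{|\alpha|+1}$. It follows that $\phi^e(u)\in H^0(Y,N+P)$ lies in $\I^{|\alpha|}$ and has leading term $\sigma^i\phi_G^e(sw)z^\alpha$. Together with \eqref{onto}, this proves \eqref{step}.

\emph{Step 4: conclusion.} By (a), $\Lambda(0,H,1)$ holds. By \eqref{jets}, so does $\Lambda(0,rB,(c+1)r)$. Assume $\Lambda(i,H,1)$. Multiplying sections and using (a), we get $\Lambda(i,M_0,(c+1)r+1)$. Applying \eqref{step} $r$ times gives $\Lambda(i,H+rD,1)$. This implies $\Lambda(i+1,H,1)$, because $\sigma H^0(G,H)\subseteq H^0(G,H+rD)$. Therefore $H^0(Y,irD+H)\ne0$ for all $i$, and $D$ is pseudo-effective on the generic fiber.
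\end{proof}

\section{ACC and finiteness for pseudo-effective thresholds}

Given a polarized pair of dimension $n$ in positive characteristic whose boundary has support $S$, we now always measure degrees with the divisor $A$ of \eqref{A}. We first compare $X$ with a fiber of bounded degree. We then show that such fibers have few thresholds.

\begin{proposition}\label{compare}
Fix $n$ and a function $\eta\colon\zz_{>0}\to\qq\cap(0,\frac12]$. There is $g_0$ with the following property. Every polarized pair $(X,S;L)$ of dimension $n$ in positive characteristic, with $S$ reduced, has a fibration whose generic fiber $G$ has degree $g\le g_0$ and satisfies
\[
\tau(G,\Delta;L)\le\tau(X,\Delta;L)\le\max\{\eta(g),\,\tau(G,\Delta;L)\}
\]
for every $\Delta$ with support $S$ and coefficients in $[\eta(g),1-\eta(g)]$.
\end{proposition}

\begin{proof}
Put $\delta(g)=\eta(g)/(m(n+2))$ and apply Theorem \ref{fibration} with $a(g)=\lceil(n+2)/\delta(g)\rceil$. Write $\eta$ and $\delta$ for the values at the resulting degree $g$. By continuity we may assume that $\Delta$ is rational. Let $t>\max\{\eta,\tau(G,\Delta;L)\}$ be rational, and put
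\[
\lambda=1+\delta(m+1),\qquad\Theta=\lambda\Delta-\delta mS,\qquad B=\delta A+(\lambda t-\eta)L .
\]
By \eqref{A},
\[
K_X+\Theta+B=\lambda(K_X+\Delta+tL),
\]
which is big on $G$. A coefficient $d$ of $\Delta$ gives a coefficient of $\Theta$ in $[d-\delta m,d+\delta]\subseteq[0,1)$. The divisor $B$ is ample, and $B-(c+2)E$ is nef for $c=\dim Z\le n$.

We apply Theorem \ref{extension} with $R=F$ and $Y=X_F$. If $u_1,\dots,u_c$ is a separating transcendence basis of $F/k$, then the functions $z_j=f^*u_j\otimes1-1\otimes u_j$ generate the ideal of $G$ near $G$. Hypotheses (1) and (2) now follow from the description of $G$ in Section 2. So $K_X+\Delta+tL$ is pseudo-effective on $X_F$, and hence on $X$.
\end{proof}

Taking $\eta$ constant and less than $\epsilon$ gives the structure theorem.

\begin{corollary}\label{structure}
Fix $n$ and $\epsilon>0$. Let $(X,\Delta;L)$ be a polarized pair of dimension $n$ in positive characteristic, with nonzero coefficients in $[\epsilon,1-\epsilon]$ and with $\tau(X,\Delta;L)\ge\epsilon$. Then $X$ has a fibration whose generic fiber $G$ has degree bounded in terms of $n$ and $\epsilon$, and
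\[
\tau(X,\Delta;L)=\tau(G,\Delta;L).
\]
\end{corollary}

Since $A-S$ is ample, the divisor $S|_G$ has degree at most $\deg G$. In particular it has at most $\deg G$ components.

\begin{proposition}\label{bounded}
Fix $n$, $g$ and $d_1,\dots,d_s\in[0,1]$. Consider all polarized pairs $(X,S;L)$ of dimension $n$ in positive characteristic with $S$ reduced, and all their fibrations such that $\deg G\le g$ and $S|_G$ has $s$ components $D_1,\dots,D_s$. Then $\tau(G,\sum d_jD_j;L)$ takes only finitely many values.
\end{proposition}

\begin{proof}
We may assume $\dim G>0$.

\emph{Step 1: a parameter space.} Let $W$ be $X$ or a component of $S$ dominating $Z$. A general closed fiber $W_z$ is regularly embedded in $W$ with trivial normal bundle. By Riemann--Roch \cite[Corollary 18.3.1]{Ful98}, its Hilbert polynomial is
\[
\chi(W_z,lA)=\int_{W_z}e^{lA}\operatorname{td}(T_W).
\]
The bundle $\Omega^1_W(2A)$ is globally generated, and $(2n+1)A-c_1(\Omega^1_W(2A))$ is nef by Proposition \ref{veryample}. Schur classes of a globally generated bundle are non-negative \cite[Example 12.1.7]{Ful98}. So on effective cycles each Chern monomial of degree $i$ lies between $0$ and $c_1^i$. Thus the intersection numbers on $W_z$ of these monomials with powers of $A$ are integers between $0$ and $(2n+1)^ng$. By generic flatness, only finitely many Hilbert polynomials occur for $G$ and the $D_j$.

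Embed $X$ in $\pp^{2n+1}$ by a subsystem of $|A|$. Then $(G,D_1,\dots,D_s)$ is an $F$-point of a fixed scheme $T$ of finite type over $\zz$, a finite union of Hilbert schemes of subschemes with $s$ marked subschemes. Call a point $h\in T$ \emph{good} if the fiber $G_h$ is regular with $H^0(\oo_{G_h})=\kappa(h)$, the $D_{j,h}$ are the distinct components of an snc divisor, and
\begin{equation}\label{Lh}
L_h:=\frac{1}{m(n+2)}\Bigl(\oo(1)-(m+1)K_{G_h}-m\sum D_{j,h}\Bigr)
\end{equation}
is ample. For such $h$ put $\tau_h=\tau(G_h,\sum d_jD_{j,h};L_h)$. By faithfully flat descent and \eqref{A}, the image $h$ of our $F$-point is good, and $\tau_h$ is the threshold of $G$.

\emph{Step 2: Noetherian induction.} It suffices to show that every integral closed subscheme $T'\subseteq T$ has a dense open subset on whose good points $\tau_h$ is constant. Replace $T'$ by its regular locus and let $\zeta$ be its generic point. We may assume that there are good points. Let $h$ be any one of them, let $R$ be the completion of $\oo_{T',h}$, and let $Y\to\Spec R$ be the universal family, with subschemes $D_{j,R}$.

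By flatness, the $D_{j,R}$ are Cartier divisors, $Y$ is regular along $G_h$, and hypothesis (1) of Theorem \ref{extension} holds for $G_h$ and a regular system of parameters $z_1,\dots,z_c$ of $R$. By properness, $Y$ is regular and integral, and $\sum D_{j,R}$ is snc with components $D_{j,R}$. As $R$ is complete, every stratum has connected closed fiber, which is hypothesis (2). Formula \eqref{Lh} defines an ample $\qq$-divisor $L_R$ on $Y$. By descent and semicontinuity, $\zeta$ is good, $\tau_\zeta$ is the threshold of the generic fiber of $Y$, and $\tau_h\le\tau_\zeta$.

Suppose that $\zeta$ has characteristic zero. After shrinking $T'$, the family is smooth with relative snc boundary and relatively ample polarization. Lemma \ref{spread} then applies.

Suppose that $\zeta$ has characteristic $p$. Let $t>\tau_h$ be rational. Choose rational numbers $\theta_j\in[0,1)$ with $\theta_j\le d_j$, so close to $d_j$ that $K_Y+\sum\theta_jD_{j,R}+tL_R$ is big on $G_h$. The ideal of $G_h$ is generated by global functions. So $-E$ is globally generated on the blow-up, and hypothesis (3) holds for $B=tL_R$. Theorem \ref{extension} gives $\tau_\zeta\le t$. Hence $\tau_h=\tau_\zeta$ for every good $h\in T'$.
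\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Spread out a polarized pair of characteristic zero over a finitely generated ring. Lemma \ref{spread} shows that each element of $\T^0_n(I)$ belongs to $\T_n^p(I)$ for all large $p$. So in (1) and (2) we need only consider positive characteristics.

Part (2) follows from Corollary \ref{structure}, applied with a smaller $\epsilon$ if necessary, and Proposition \ref{bounded}. Indeed, only finitely many vectors $(d_1,\dots,d_s)$ occur.

For (1), we may assume $1\in I$. Let $d_0=\min(I\setminus\{0\})$. Let $\mathcal G_g$ be the set of thresholds $\tau(G,\Delta;L)$ of generic fibers of degree $g$, where $(X,\Delta;L)$ has dimension $n$ and coefficients in $I$. We claim that $\mathcal G_g$ satisfies the ACC.

Take a sequence $\tau_i=\tau(G_i,\sum_jd_{ij}D_{ij};L_i)$ in $\mathcal G_g$. After passing to a subsequence, the number of components is constant and each sequence $(d_{ij})_i$ is non-decreasing, with limit $d_j>0$. By Proposition \ref{bounded}, we may also assume that $\tau(G_i,\sum_jd_jD_{ij};L_i)$ is a constant $\tau'$. There are $\eta_i\to0$ with $(1-\eta_i)d_j\le d_{ij}\le d_j$. By \eqref{convex},
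\[
\tau'\le\tau_i\le\tau'+(n+1)\eta_i .
\]
So the sequence is not strictly increasing, which proves the claim.

Now fix $\tau_\infty>0$. For each $g$ choose $\gamma(g)>0$ such that $\mathcal G_g$ misses the interval $(\tau_\infty-\gamma(g),\tau_\infty)$. Choose a positive rational $\eta(g)\le d_0/2$ with $(n+1)\eta(g)\le\gamma(g)/2$, and let $g_0$ be given by Proposition \ref{compare}.

Suppose that $\tau(X,\Delta;L)<\tau_\infty$. Let $G$, of degree $g\le g_0$, be the fiber given by that proposition for $S=\Supp\Delta$, and write $\eta=\eta(g)$. Then $\tau(G,\Delta;L)<\tau_\infty$, and so $\tau(G,\Delta;L)\le\tau_\infty-\gamma(g)$. The coefficients of $(1-\eta)\Delta$ lie in $[\eta,1-\eta]$. By Proposition \ref{compare} and \eqref{convex},
\[
\tau(X,\Delta;L)\le\tau(X,(1-\eta)\Delta;L)\le\tau(G,\Delta;L)+(n+1)\eta\le\tau_\infty-\tfrac12\min_{g'\le g_0}\gamma(g').
\]
Thus $\T_n(I)$ does not accumulate to $\tau_\infty$ from below. Since $\T_n(I)\subseteq[0,n+1]$, this proves (1).

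For (3), the set $\T^0_n(I)\cap[\epsilon,\infty)$ is finite by (2), so it lies in $\T^p_n(I)$ for large $p$. Conversely, by Corollary \ref{structure}, every $\tau\in\T^p_n(I)\cap[\epsilon,\infty)$ equals $\tau_h$ for a good point $h$ of characteristic $p$. Only finitely many schemes $T$ and coefficient vectors are involved. The Noetherian induction above divides each $T$ into finitely many integral locally closed pieces. For large $p$, the point $h$ lies in a piece whose generic point $\zeta$ has characteristic zero and over which the family is smooth. Moreover $\tau=\tau_\zeta$.

Assume also that $p\nmid m(n+2)$. The line bundle in parentheses in \eqref{Lh} is divisible by $m(n+2)$ on a geometric fiber over $h$. By the Kummer sequence and smooth proper base change, the same holds over $\zeta$. So $\tau$ is the threshold of a polarized pair of dimension at most $n$ in characteristic zero. Taking the product with a polarized abelian variety shows that $\tau\in\T^0_n(I)$.
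\end{proof}

The restriction $1\notin I$ in part (2) is necessary in every characteristic.

\begin{example}
Let $X$ be the Hirzebruch surface with negative section $C_0$, where $C_0^2=-e$, and with fiber class $f$. Let $L=C_0+(e+1)f$. Then
\[
K_X+C_0+tL\equiv(t-1)C_0+\bigl(t(e+1)-e-2\bigr)f,
\]
so $\tau(X,C_0;L)=1+\frac1{e+1}$. These numbers decrease to $1$, the threshold of the generic fiber of the ruling.
\end{example}

\section{Effective birationality}

In characteristic zero the following statement is a special case of a theorem of Birkar and Zhang \cite{BZ16}. The passage from the ACC to birationality follows \cite[Section 4]{DiC12}.

\begin{corollary}
Fix $n$ and a DCC set $I\subseteq[0,1]$. There is an integer $l_0=l_0(n,I)$ such that if
\begin{enumerate}
\item $(X,\Delta;L)$ is a polarized pair of dimension $n$ in any characteristic $p>0$,
\item the nonzero coefficients of $\Delta$ lie in $I$, and
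\item $K_X+\Delta+L$ is big,
\end{enumerate}
then $|\lfloor l(K_X+\Delta+L)\rfloor|$ defines a birational map for every $l\ge l_0$.
\end{corollary}

\begin{proof}
We may assume $1\in I$. Put $d_0=\min(I\setminus\{0\})$, $D=K_X+\Delta+L$ and $S=\Supp\Delta$, and let $A$ be as in \eqref{A}. Write $P\preceq P'$ if $P'-P$ is pseudo-effective.

Since $D$ is big, $\tau(X,\Delta;L)<1$. By Theorem \ref{main} the threshold is at most $1-\gamma$, where $\gamma=\gamma(n,I)>0$. Together with Lemma \ref{mori} this gives
\[
\gamma L\preceq D,\qquad K_X\preceq D,\qquad d_0S\preceq\Delta\preceq D+nL .
\]
So $K_X+S+(n+1)A\preceq CD$ for a constant $C=C(n,I)$. Hence the Cartier divisor $N=\lfloor lD\rfloor-K_X-(n+1)A$ is big for $l>C$.

Choose an ample $M$ with $H^i(X,K_X+M+jA)=0$ for all $i>0$ and $j\ge0$. Choose $q=p^e$ such that $qN-M$ has a nonzero section. The sheaf $(\Fr^e_*\oo_X(K_X+M))\otimes\oo_X(nA)$ is $0$-regular with respect to $A$, hence globally generated. Multiplication by the section, followed by the trace, gives a nonzero map from this sheaf to $\oo_X(K_X+N+nA)$. So $\lfloor lD\rfloor-A=K_X+N+nA$ has a nonzero section. Since $A$ is very ample, $|\lfloor lD\rfloor|$ is birational.
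\end{proof}

Our argument needs $L$ to be ample already in Lemma \ref{mori}. In characteristic zero nef and big suffices by \cite{HL20}, which suggests the following.

\begin{question}
Does Theorem \ref{spectrum} hold in positive characteristic when $L$ is only nef and big?
\end{question}

\end{document}
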